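\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\C}{\mathbb C}
\newcommand{\Mat}{\mathbb M}
\newcommand{\N}{\mathcal N}
\newcommand{\U}{\mathcal U}
\newcommand{\vnotimes}{\,\overline{\otimes}\,}

\begin{document}

\title{Close II$_1$ factors in the trace norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a trace norm form of the Kadison--Kastler conjecture: II$_1$ factors whose unit balls are close as subsets of a Hilbert space are isomorphic or anti-isomorphic, up to an amplification near $1$. We also show that the free group factors are not Ulam stable. They have arbitrarily accurate approximate automorphisms which stay a fixed distance from every homomorphism.
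\end{abstract}

\maketitle

\section{Introduction}

Kadison and Kastler \cite{KK} conjectured that von Neumann algebras whose unit balls are close in operator norm must be isomorphic. The amenable case was settled in the 1970s (see \cite{C80}), and the first nonamenable examples came in \cite{Duke}. In \cite{Struct}, Cameron, Christensen, Sinclair, Smith, White and Wiggins showed that close II$_1$ factors share property $\Gamma$, solidity, primeness and their Cartan structure. They asked about property (T), fundamental groups, outer automorphism groups and subfactors. The recent preprint \cite{OA1} proves the conjecture in its strongest form, and so answers these questions for the operator norm.

Much less is known for the trace norm, which gives a far weaker notion of closeness. Christensen \cite{C79} treated subalgebras of one finite von Neumann algebra; see also \cite{PSS}. Without an ambient finite algebra, the result we know of is due to Alekseev and Thom \cite{AT}. They show that the hyperfinite II$_1$ factor $R$ is \emph{Ulam stable}: a map from $R$ to a II$_1$ factor which is approximately a $*$-homomorphism, uniformly on the unit ball in trace norm, is near a $*$-homomorphism into a small amplification of the target. Related results for matrix algebras give rigidity theorems for reduced products \cite{DT}.

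This paper treats nonamenable factors, and has two main results. The first, Theorem \ref{Close}, says that any two II$_1$ factors whose unit balls are close in a common Hilbert space are isomorphic or anti-isomorphic, up to an amplification near $1$. The properties just listed therefore transfer under this much weaker hypothesis. The second, Theorem \ref{Main}, says that Ulam stability fails for every free product of two diffuse tracial algebras, in particular for $L\mathbb F_2$, and also for the McDuff factor $L\mathbb F_2\vnotimes R$. We know of no earlier example of a II$_1$ factor which is not Ulam stable. Theorem \ref{Linear} identifies the only obstruction: an approximate homomorphism is near a homomorphism exactly when it is near a linear map.

We now give the definitions. We write $\tau$ for the trace of a II$_1$ factor $M$, $(M)_1$ for its operator norm unit ball and $\U(M)$ for its unitary group. No separability is assumed.

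\begin{definition}
Let $M$ and $N$ be II$_1$ factors.
\begin{enumerate}[(i)]
\item $d_2(M,N)$ is the infimum of the Hausdorff distances between $i((M)_1)$ and $j((N)_1)$, where $i$ and $j$ are linear isometries of $L^2(M)$ and $L^2(N)$ into a common Hilbert space.
\item A map $\varphi:(M)_1\to(N)_1$ is an \emph{$\eps$-homomorphism} if each of
\begin{gather*}
\varphi(1)-1,\qquad \varphi(x^*)-\varphi(x)^*,\qquad \varphi(xy)-\varphi(x)\varphi(y),\\
\varphi(\lambda x+\mu y)-\lambda\varphi(x)-\mu\varphi(y)
\end{gather*}
has $\|\cdot\|_2$-norm at most $\eps$, whenever $|\lambda|,|\mu|\leq1$ and the arguments lie in $(M)_1$. It is an \emph{$\eps$-isomorphism} if, in addition, it changes $\|\cdot\|_2$ by at most $\eps$ and its range is $\eps$-dense in $(N)_1$ for $\|\cdot\|_2$.
\end{enumerate}
\end{definition}

Factors which are close in the Kadison--Kastler metric $d$ are close for $d_2$. Indeed, suppose that $d(M,N)<\gamma<1$, and amplify the representation so that $M$ has a trace vector $\xi$. By \cite[Lemma 2.15]{Duke}, the state of $N$ given by $\xi$ is within $5\gamma$ of its trace. After a further amplification, the Powers--St\o rmer inequality provides a trace vector $\eta$ for $N$ with $\|\xi-\eta\|^2\leq5\gamma$. The isometries $x\mapsto x\xi$ and $y\mapsto y\eta$ then give $d_2(M,N)\leq\gamma+\sqrt{5\gamma}$. On the other hand, $d_2(N,N^\op)=0$, and $d_2(N,N^t)\to0$ as $t\to1$. So the conclusion of Theorem \ref{Close} has to allow both opposites and amplifications.

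We will use the following theorem from \cite{Go}; a short proof is in \cite{HL}.

\begin{theorem}[Goldstein]\label{Goldstein}
Let $B$ be a bounded bilinear form on a $\mathrm C^*$-algebra $A$ such that $B(a,b)=0$ whenever $a$ and $b$ are self-adjoint and $ab=0$. Then there are $f,g\in A^*$ with $B(x,y)=f(xy)+g(yx)$ for all $x,y\in A$.
\end{theorem}

Section \ref{S2} contains the positive results, and Section \ref{S3} constructs the approximate automorphisms. Section \ref{S4} records some questions that we have not settled. We repeatedly use the fact that each contraction in a finite von Neumann algebra is the average of two unitaries. All constants implied by $O(\cdot)$ are universal.

\section{Linear maps and stable isomorphisms}\label{S2}

The main step in this section is to turn a linear map near an approximate homomorphism into a completely positive one. As $\U(M)$ need not be amenable, we average along a random walk and use the fact that most increments of a bounded submartingale are small. This is a finite version of the idea behind the constancy of bounded bi-harmonic functions \cite{Kai}. Das and Peterson \cite{DP} brought that idea to II$_1$ factors; compare also the work on cohomology in \cite{OA2}.

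\begin{lemma}\label{Walk}
Let $N$ be a $\mathrm{II}_1$ factor, let $G$ be a group, and let $F:G\to L^1(N)_+$ satisfy $\tau(F(g))\leq4$ for all $g$. Let $S\subseteq G$ be finite and nonempty, and let $\eta>0$. Then there are $a\in G$ and a finitely supported probability measure $\beta$ on $G$ such that
\[
h_x=\sum_b\beta(b)F(axb),\qquad h=\frac1{|S|}\sum_{x\in S}h_x
\]
satisfy $\|(h_x-h)(1+h)^{-1}\|_1<\eta$ for all $x\in S$.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_n$ be independent and uniformly distributed in $S$. Let $m_l$ be the conditional expectation of $F(g_1\cdots g_n)$ given $g_1,\dots,g_l$. The random variables $\tau((1+m_l)^{-1})$, $0\leq l\leq n$, lie in $[0,1]$. Hence, for some $l\geq1$ and some values of $g_1,\dots,g_{l-1}$, the conditional expectation of their $l$-th increment is at most $1/n$.

Put $a=g_1\cdots g_{l-1}$, and let $\beta$ be the law of $g_{l+1}\cdots g_n$. Write $r_x=(1+h_x)^{-1}$, $r=(1+h)^{-1}$ and $k_x=h_x-h$. The resolvent identity gives $r_x=r-rk_xr+rk_xr_xk_xr$. Since $\sum_xk_x=0$,
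\[
\frac1{|S|}\sum_{x\in S}\|r_x^{1/2}k_xr\|_2^2=\frac1{|S|}\sum_{x\in S}\tau(r_x-r)\leq\frac1n.
\]
Thus $\|k_xr\|_1\leq\|(1+h_x)^{1/2}\|_2\|r_x^{1/2}k_xr\|_2\leq(5|S|/n)^{1/2}$, which is less than $\eta$ for large $n$.
\end{proof}

\begin{lemma}\label{CP}
Let $M$ and $N$ be $\mathrm{II}_1$ factors, let $\delta\leq1$, and let $\varphi:(M)_1\to(N)_1$ be a $\delta$-homomorphism. Suppose that a linear map $L:M\to L^2(N)$ satisfies
\begin{equation}\label{NearLinear}
\|L(u)-\varphi(u)\|_2\leq\delta,\qquad u\in\U(M).
\end{equation}
Then there is a unital completely positive map $\Phi:M\to N$ with $\|\Phi(u)-\varphi(u)\|_1=O(\delta)$ for all $u\in\U(M)$.
\end{lemma}

\begin{proof}
For unitaries $u,v$ we have $\|L(u)\|_2\leq2$ and
\begin{equation}\label{LL}
\|L(u)L(v)^*-\varphi(u)\varphi(v)^*\|_1\leq3\delta.
\end{equation}
Given a finite nonempty $S\subseteq\U(M)$ and $\eta>0$, apply Lemma \ref{Walk} to $F(g)=L(g)L(g)^*$ to obtain $a$, $\beta$ and $h$. Put $c=2(1+h)^{-1}\varphi(a)$, and define a sesquilinear map $M\times M\to L^1(N)$ by
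\[
Q_{S,\eta}(x,y)=\sum_b\beta(b)\,c^*L(axb)L(ayb)^*c.
\]
Since $4h(1+h)^{-2}\leq1$, we have
\begin{equation}\label{Diag}
0\leq c^*hc\leq1,\qquad \|Q_{S,\eta}(u,u)-c^*hc\|_1\leq4\eta\quad(u\in S).
\end{equation}
By \eqref{LL}, $\|2(1+h)^{-1}-1\|_1\leq\|h-1\|_1=O(\delta)$. Also
\[
\|\varphi(a)^*\varphi(aub)\varphi(avb)^*\varphi(a)-\varphi(uv^*)\|_2=O(\delta)
\]
for all unitaries $u,v,b$. Together with \eqref{LL}, these estimates give
\begin{equation}\label{Off}
\|Q_{S,\eta}(u,v)-\varphi(uv^*)\|_1=O(\delta),\qquad u,v\in\U(M).
\end{equation}

Regard $L^1(N)$ as a subspace of $N^*$. Let $Q(x,y)$ be the weak$^*$ limit of $Q_{S,\eta}(x,y)$ along an ultrafilter for which $S$ exhausts $\U(M)$ and $\eta\to0$. By \eqref{Diag}, there is $h_0\in N$ with $0\leq h_0\leq1$ and $Q(u,u)=h_0$ for every unitary $u$. The inequalities
\begin{equation}\label{Pos}
\sum_{i,j}Q(x_i,x_j)(y_jy_i^*)\geq0,\qquad x_i\in M,\ y_i\in N,
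\end{equation}
hold for each $Q_{S,\eta}$, and so for $Q$. By Cauchy--Schwarz, $|Q(u,v)(y_2y_1^*)|\leq\|y_1\|_2\|y_2\|_2$ for unitaries $u,v$. Thus $Q(u,v)\in(N)_1$, and $Q$ is a bounded sesquilinear map into $N$. It satisfies \eqref{Off}, and the matrices $[Q(x_i,x_j)]$ are positive by \eqref{Pos}.

Let $e,f\in M$ be orthogonal projections, and put $u=ze+z'f+(1-e-f)$, where $|z|=|z'|=1$. The coefficient of $z\overline{z'}$ in the constant function $Q(u,u)$ is $Q(e,f)$, which therefore vanishes. By the spectral theorem, $Q(x,y)=0$ whenever $x,y$ are self-adjoint and $xy=0$. So for each $\rho\in N_*$, Theorem \ref{Goldstein} provides $f_\rho,g_\rho\in M^*$ with
\[
\rho(Q(x,y))=f_\rho(xy^*)+g_\rho(y^*x).
\]

By Dixmier's approximation theorem, there is a net of finitely supported probability measures $\lambda$ on $\U(M)$ such that $\sum_w\lambda(w)w^*zw\to\tau(z)1$ in norm for all $z\in M$. Let $Q'$ be a pointwise weak$^*$ cluster point of the maps $(x,y)\mapsto\sum_w\lambda(w)Q(xw,yw)$. Then
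\[
\rho(Q'(x,y))=f_\rho(xy^*)+g_\rho(1)\tau(xy^*).
\]
Hence $Q'(x,y)=\Phi_0(xy^*)$, where $\Phi_0(z)=Q'(z,1)$. The matrices $[\Phi_0(x_ix_j^*)]$ are positive, so $\Phi_0$ is completely positive. Moreover $\Phi_0(1)=h_0$, and \eqref{Off} gives $\|\Phi_0(u)-\varphi(u)\|_1=O(\delta)$. In particular $\|1-h_0\|_1=O(\delta)$, so we may take $\Phi=\Phi_0+\tau(\cdot)(1-h_0)$.
\end{proof}

To pass from $\Phi$ to a homomorphism we use Christensen's convexity argument from \cite{C79}.

\begin{lemma}\label{Convex}
Let $e$ be a projection of finite trace in a semifinite von Neumann algebra $(\N,\Tr)$. Let $G\subseteq\U(\N)$ be a group with $\|ueu^*-e\|_2\leq\eta$ for all $u\in G$. Then there is a projection $f\in G'\cap\N$ with $\|f-e\|_2\leq2\eta$.
\end{lemma}

\begin{proof}
The element $k$ of least norm in the $\|\cdot\|_2$-closed convex hull of $\{ueu^*:u\in G\}$ commutes with $G$, and satisfies $0\leq k\leq1$ and $\|k-e\|_2\leq\eta$. Among projections $p$ of finite trace, $\|k-p\|_2^2=\Tr(k^2)+\Tr(p(1-2k))$ is minimised by $f=1_{[1/2,1]}(k)$. So $\|k-f\|_2\leq\eta$.
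\end{proof}

\begin{theorem}\label{Linear}
There are universal constants $C,\delta_0>0$ with the following property. Let $M$ and $N$ be $\mathrm{II}_1$ factors, let $\delta\leq\delta_0$, and let $\varphi:(M)_1\to(N)_1$ be a $\delta$-homomorphism satisfying \eqref{NearLinear} for some linear map $L$. Then there are a semifinite factor $(\N,\Tr)$, a projection $e\in\N$ of trace one with $e\N e=N$, and a normal $*$-homomorphism $\theta:M\to\N$ such that
\[
|\Tr(\theta(1))-1|\leq C\delta,\qquad \sup_{x\in(M)_1}\|\theta(x)-\varphi(x)\|_2\leq C\sqrt\delta.
\]
If $\varphi$ is a $\delta$-isomorphism, we can also arrange that $\theta(M)=\theta(1)\N\theta(1)$.
\end{theorem}

\begin{proof}
Take $\Phi$ from Lemma \ref{CP}. For unitaries $u$ we have $\|\Phi(u)-\varphi(u)\|_2^2=O(\delta)$ and
\[
\|\Phi(u)\|_2\geq\|\Phi(u)\|_1\geq\|\varphi(u)\|_2^2-O(\delta)\geq1-O(\delta).
\]
The Stinespring space of $\Phi$ carries a representation $\pi$ of $M$ and a commuting normal right action of $N$, and contains $L^2(N)$ as a right submodule. Let $\N$ be the commutant of the right action, and let $e$ be the projection onto $L^2(N)$. Then $\N$ is a semifinite factor, $e\N e=N$ and $e\pi(x)e=\Phi(x)$. Normalising by $\Tr(e)=1$, we find
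\[
\|\pi(u)e\pi(u)^*-e\|_2^2=2-2\|\Phi(u)\|_2^2=O(\delta).
\]
Lemma \ref{Convex} gives a projection $f\in\pi(M)'\cap\N$ with $|\Tr(f)-1|\leq\|f-e\|_2^2=O(\delta)$. Put $\theta(x)=\pi(x)f$. Then $\Tr\circ\theta$ is a multiple of $\tau$, so $\theta$ is normal. As $\|\theta(u)-\Phi(u)\|_2\leq2\|f-e\|_2$, the required estimate holds on unitaries, and hence on $(M)_1$.

Suppose that $\varphi$ is a $\delta$-isomorphism. Put $N_1=f\N f$ and $P=\theta(M)$. A unitary $w\in N_1$ is within $O(\sqrt\delta)$ of $ewe\in(N)_1$, so $\|w-E_P(w)\|_2=O(\sqrt\delta)$. Give $N_1$ its normalised trace. In the basic construction $\langle N_1,e_P\rangle$,
\[
\|we_Pw^*-e_P\|_2^2=2\|w-E_P(w)\|_2^2=O(\delta).
\]
Lemma \ref{Convex} gives a projection $f'\in N_1'\cap\langle N_1,e_P\rangle$ with $\|f'-e_P\|_2^2=O(\delta)$. It is right multiplication by a projection $q\in P'\cap N_1$. We have $\tau(q)=\Tr(f'e_P)=1-O(\delta)$ and
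\[
[qN_1q:Pq]\leq\dim(L^2(N_1)q)_P=\Tr(f')=1+O(\delta).
\]
An index less than $2$ equals $1$ by \cite{Jo}, so $Pq=qN_1q$ if $\delta_0$ is small enough. Now replace $\theta$ by $\theta(\cdot)q$.
\end{proof}

Conversely, if $\varphi$ is near such a homomorphism $\theta$, then it is near the linear map $e\theta(\cdot)e$.

The next lemma recognises approximate isomorphisms from inner products. It is used in the proofs of both main theorems.

\begin{lemma}\label{Isometry}
For every $\eps>0$ there is $\delta>0$ with the following property. Let $M$ and $N$ be $\mathrm{II}_1$ factors. Suppose that $\varphi:(M)_1\to(N)_1$ has $\delta$-dense range for $\|\cdot\|_2$, that $\varphi(1)=1$, and that
\[
|\tau(\varphi(x)^*\varphi(y))-\tau(x^*y)|\leq\delta,\qquad x,y\in(M)_1.
\]
Then $\varphi$ is an $\eps$-isomorphism from $M$ to $N$, or from $M$ to $N^\op$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $\varphi_n:(M_n)_1\to(N_n)_1$ for a fixed $\eps$, with $\delta_n\to0$. The tracial ultraproducts $\mathbf M$ of the $M_n$ and $\mathbf N$ of the $N_n$ are II$_1$ factors. The map $(x_n)\mapsto(\varphi_n(x_n))$ is a well defined surjection $(\mathbf M)_1\to(\mathbf N)_1$ which preserves inner products. It therefore extends to a linear bijection $\mathbf M\to\mathbf N$. This bijection is unital and identifies the unit balls, so by Kadison's theorem on isometries \cite{Ka} it is a $*$-isomorphism or a $*$-anti-isomorphism. Sequences witnessing that the $\varphi_n$ are not $\eps$-isomorphisms to $N_n$, respectively $N_n^\op$, contradict these two alternatives.
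\end{proof}

\begin{theorem}\label{Close}
For every $\eps>0$ there is $\gamma>0$ with the following property. If $M$ and $N$ are $\mathrm{II}_1$ factors with $d_2(M,N)<\gamma$, then $M$ is isomorphic or anti-isomorphic to $N^t$ for some $t$ with $|t-1|<\eps$.
\end{theorem}

\begin{proof}
Take isometries $i$ and $j$ witnessing $d_2(M,N)<\gamma<1$, and choose $y\in(N)_1$ with $\|i(1)-j(y)\|<\gamma$. Write $y=w|y|$ with $w$ unitary. Then $\|w-y\|_2^2\leq1-\|y\|_2^2\leq2\gamma$. Replacing $j$ by $j(w\,\cdot)$, we may assume that $\|i(1)-j(1)\|\leq\gamma':=\gamma+\sqrt{2\gamma}$.

Choose $\varphi:(M)_1\to(N)_1$ with $\varphi(1)=1$ and $\|i(x)-j(\varphi(x))\|\leq\gamma'$ for all $x$. It satisfies the hypotheses of Lemma \ref{Isometry} with constant $2\gamma'$, and is uniformly within $\gamma'$ of the linear map $j^*i$. For small $\gamma$, the result follows from that lemma and Theorem \ref{Linear}, applied to $N$ or $N^\op$.
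\end{proof}

All the invariants in the following corollary are unchanged by taking amplifications and opposites.

\begin{corollary}
There is a universal $\gamma>0$ such that $\mathrm{II}_1$ factors with $d_2(M,N)<\gamma$ have the same fundamental group, isomorphic outer automorphism groups and the same set of subfactor indices. If one of them has property $\mathrm{(T)}$, has property $\Gamma$, is prime, or has a unique Cartan masa up to unitary conjugacy, then the same holds for the other.
\end{corollary}

\section{Free products}\label{S3}

Throughout this section $M=M_1*M_2$, where $M_1$ and $M_2$ are diffuse tracial von Neumann algebras. This is a II$_1$ factor, and every free group factor has this form.

Nontrivial approximate representations of free \emph{groups} can be defined one letter at a time \cite{Ro}. Here we need control on the whole unit ball of $M$, and by Theorem \ref{Linear} no linear formula can work. We describe a dense set of unitaries by pairs of unitary matrices over $M_1$ and $M_2$, joined in a feedback loop in the manner of Redheffer \cite{Re}. We then conjugate one of the two matrices by a scalar unitary which depends on the pair. The resulting phases are logarithmic, as in the twisted Hilbert space of Kalton and Peck \cite{KP} and the related near isometries of Hilbert balls \cite{Kal}.

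For a matrix $X$ over $M$, let $E(X)$ be the scalar matrix obtained by applying $\tau$ to each entry, and put $X^\circ=X-E(X)$. We write $\Tr$ for the unnormalised trace on scalar matrices, and also use $\tau$ for the normalised trace on $\Mat_k(M)$. Let $M_i^\circ=M_i\cap\ker\tau$. Then $L^2(M)=\C1\oplus K_1\oplus K_2$, where $K_i$ is the closed span of the reduced words beginning with a letter from $M_i^\circ$.

We use freeness through the following rule. Consider words $x_0y_1x_1\cdots y_mx_m$, where $x_j\in M_1$, $y_j\in M_2$, and all letters other than $x_0$ and $x_m$ have trace zero. Two such words are orthogonal if their values of $m$ differ. Otherwise their inner product is the product of the inner products of corresponding letters. Let $\Pi_m$ be the projection onto the closed span of the words with a given $m$, so that $\sum_{m\geq0}\Pi_m=1$.

\begin{definition}
A \emph{network of size $k$} is a triple $(U,V,J)$ where, for some $n\geq0$,
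\[
U=\begin{pmatrix}U_{00}&U_{01}\\U_{10}&U_{11}\end{pmatrix}\in\Mat_{k+n}(M_1)\quad\text{and}\quad V\in\Mat_n(M_2)
\]
are unitary, $J\in\Mat_n(\C)$ is self-adjoint with $\|J\|<1$, and
\[
E(V)=J,\qquad E(U_{11})=-J.
\]
We put $D=(1-J^2)^{1/2}$. For $t\in\mathbb R$, the \emph{twisted network} is $(U,D^{it}VD^{-it},J)$.
\end{definition}

Since $D$ commutes with $J$, the twisted network is again a network, and twisting by $-t$ undoes twisting by $t$. Unitarity gives
\begin{align}
E(V^{\circ*}V^\circ)&=D^2=E(V^\circ V^{\circ*}),\label{GramV}\\
E(U_{01}^*U_{01}+U_{11}^{\circ*}U_{11}^\circ)&=D^2=E(U_{10}U_{10}^*+U_{11}^\circ U_{11}^{\circ*}).\label{GramU}
\end{align}

\begin{lemma}\label{Output}
For each network of size $k$ there is a unique pair $p,q$ of $n\times k$ matrices over $L^2(M)$, with the entries of $q$ in $\C1\oplus K_1$, such that
\begin{equation}\label{Loop}
Dp=V^\circ q,\qquad Dq=U_{10}+U_{11}^\circ p.
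\end{equation}
The matrix $u=U_{00}+U_{01}p$ is a unitary in $\Mat_k(M)$. With $Y=D^{-1}V^\circ D^{-1}$, it is the sum of the orthogonal series
\begin{equation}\label{Series}
u=U_{00}+\sum_{m\geq0}U_{01}Y(U_{11}^\circ Y)^mU_{10}.
\end{equation}
\end{lemma}

\begin{proof}
Left multiplication by $M_1$ commutes with each $\Pi_m$. On $\C1\oplus K_1$, left multiplication by $M_2^\circ$ raises $m$ by one. Put $X_1=D^{-1}U_{11}^\circ$ and $X_2=D^{-1}V^\circ$. Any solution must then have $p=X_2q$ and
\[
\Pi_mq=q_m:=(X_1X_2)^mD^{-1}U_{10}.
\]
This proves uniqueness. Existence and \eqref{Series} follow once we know that $\sum_mq_m$ converges in $L^2$.

Put $G_m=E(q_mq_m^*)$. By freeness $G_{m+1}=\Psi(G_m)$, where $\Psi$ is the positive map on $\Mat_n(\C)$ given by $\Psi(Z)=E(X_1E(X_2ZX_2^*)X_1^*)$. Equations \eqref{GramV} and \eqref{GramU} give $G_0+\Psi(1)=1$. Therefore $\sum_{m<r}G_m=1-\Psi^r(1)\leq1$ for all $r$, which proves convergence.

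We can rewrite \eqref{Loop} and the definition of $u$ as
\begin{equation}\label{Scatter}
Vq=Dp+Jq,\qquad U\begin{pmatrix}1\\p\end{pmatrix}=\begin{pmatrix}u\\Dq-Jp\end{pmatrix}.
\end{equation}
Since $U$ and $V$ are unitary, we obtain the following identity in $\Mat_k(L^1(M))$:
\[
1+p^*p+q^*q=u^*u+|Dq-Jp|^2+|Dp+Jq|^2=u^*u+p^*p+q^*q.
\]
Thus $u^*u=1$, and $u$ is unitary because $\Mat_k(M)$ is finite.
\end{proof}

We call $u$ the \emph{output} of the network, and write $u_t$ for the output of the twisted network. The notation $u_t$ always refers to a specified network.

The proof of the next lemma uses the projection onto half of the Bass--Serre tree, as in the work of Julg and Valette \cite{JV}.

\begin{lemma}\label{Dense}
The outputs of networks of size $k$ are $\|\cdot\|_2$-dense in $\U(\Mat_k(M))$.
\end{lemma}

\begin{proof}
Let $e$, $e_1$ and $e_2$ be the projections of $L^2(M)$ onto $\C1$, $L^2(M_1)$ and $L^2(M_2)$. Let $P$ be the projection onto $\C1\oplus K_1^*$, where $K_1^*=\{\xi^*:\xi\in K_1\}$. We use the same symbols for amplifications of these operators. For the left action of $M$, the projection $P$ commutes with $M_1$, and $P-e$ commutes with $M_2$.

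Let $\mathcal F$ be the space of $k\times k$ matrices over $\operatorname{span}\{aeb:a,b\in M\}$. This span is a copy of the algebraic tensor product $M\otimes M$. So $\kappa_i(aeb)=ae_ib$ defines $\Mat_k(M)$-bimodule maps $\kappa_1,\kappa_2$ on $\mathcal F$. Let $\mathcal A$ be the set of $x\in\Mat_k(M)$ such that
\[
[P,x]\in\mathcal F,\qquad \kappa_1([P,x])=[e_1,x],\qquad\kappa_2([P,x])=0.
\]
It contains $\Mat_k(M_1)$, where $[P,x]=0$, and $\Mat_k(M_2)$, where $[P,x]=[e,x]$. By the Leibniz rule it is an algebra, and is closed under taking inverses in $\Mat_k(M)$. Hence it contains the Cayley transforms of the self-adjoint matrices over the algebraic free product. These are dense in $\U(\Mat_k(M))$ by Kaplansky's theorem. It therefore suffices to show that every unitary $u\in\mathcal A$ is an output.

Put $Q=u^*Pu$ and $A=Q-P\in\mathcal F$. Then
\begin{equation}\label{Kappa}
\kappa_1(A)=u^*e_1u-e_1,\qquad\kappa_2(A)=0.
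\end{equation}
The operator trace of $aeb$ and the basic construction trace of $ae_2b$ both equal $\tau(ab)$, so $A$ has trace zero. Its range $F$ is finite dimensional, consists of columns with entries in $M$, and reduces $P$ and $Q$.

By the structure theorem for two projections, $F$ is the sum of two-dimensional irreducible blocks and the spaces $\operatorname{ran}P\cap\ker Q$ and $\ker P\cap\operatorname{ran}Q$. The last two have equal dimension, since $A$ has trace zero. We can therefore choose orthonormal bases $\xi_1,\dots,\xi_n$ of $PF$ and $\eta_1,\dots,\eta_n$ of $(1-P)F$, and numbers $c_j\in[0,1)$, such that
\[
s_j\eta_j+c_j\xi_j\quad\text{and}\quad s_j\xi_j-c_j\eta_j,\qquad s_j=(1-c_j^2)^{1/2},
\]
are orthonormal bases of $QF$ and $(1-Q)F$ respectively.

Put $J=\diag(c_j)$ and $D=\diag(s_j)$. Let $q$ and $p$ be the $n\times k$ matrices over $M$ with rows $\xi_j^*$ and $\eta_j^*$. The entries of $q$ lie in $\C1\oplus K_1$, and those of $p$ lie in $K_2$. Write $q'=Dp+Jq$ and $p'=Dq-Jp$. The projection onto a unit column $\xi$ is $\xi e\xi^*$, so
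\[
A=q'^*eq'-q^*eq=p^*ep-p'^*ep'.
\]
Now \eqref{Kappa} gives
\begin{equation}\label{Balance}
q^*e_2q=q'^*e_2q',\qquad z^*e_1z=z'^*e_1z',\qquad\text{where }z=\binom1p,\ z'=\binom u{p'}.
\end{equation}
We have $E(qq^*)=1$ and $E(zz^*)=1$. The space $M_2^\circ(\C1\oplus K_1)$ is orthogonal to $\C1\oplus K_1$, and likewise with the indices exchanged. It follows that $E_{M_2}(qq^*)=1$ and $E_{M_1}(zz^*)=1$.

Put $V=E_{M_2}(q'q^*)$, $T=e_2q$ and $T'=e_2q'$. Then $TT^*=e_2$, and \eqref{Balance} shows that $T$ and $T'$ are partial isometries with the same initial projection. Hence
\[
e_2q'=T'T^*T=e_2Vq,\qquad V^*Ve_2=TT'^*T'T^*=e_2.
\]
So $q'=Vq$, and $V$ is unitary. In the same way $U=E_{M_1}(z'z^*)$ is unitary and $z'=Uz$. Since $E(pq^*)=0$, we have $E(V)=E(q'q^*)=J$ and $E(U_{11})=E(p'p^*)=-J$. Thus $(U,V,J)$ is a network for which \eqref{Scatter} holds. By the uniqueness in Lemma \ref{Output}, its output is $u$.
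\end{proof}

Twisting changes each $M_2$-letter in \eqref{Series}, and these words are arbitrarily long. To stop the errors from accumulating, we continue analytically in $t$. The following estimate is of the kind familiar from Lieb's concavity theorem \cite{Li}. All scalar matrix spaces carry the Hilbert--Schmidt norm.

\begin{lemma}\label{Strip}
Let $(X_\sigma)$ and $(X'_\sigma)$ be finite families in $\Mat_n(M)$ and $\Mat_{n'}(M)$, with the same index set. Suppose that $\Delta$ is a positive invertible scalar matrix with
\[
\sum_\sigma E(X_\sigma^*X_\sigma)=\Delta^2=\sum_\sigma E(X_\sigma X_\sigma^*),
\]
and that $\Delta'$ is related to $(X'_\sigma)$ in the same way. Then, for $|\re z|\leq\frac12$,
\[
T_z(Z)=\sum_\sigma\Delta^{-\frac12-z}E\big(X_\sigma^*\Delta^{-\frac12+z}Z\Delta'^{-\frac12-z}X'_\sigma\big)\Delta'^{-\frac12+z}
\]
is a contraction on $\Mat_{n,n'}(\C)$.
\end{lemma}

\begin{proof}
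Changing the imaginary part of $z$ composes $T_z$ with unitary operators. By the three lines theorem, it suffices to consider $z=\pm\frac12$. For $Z,W\in\Mat_{n,n'}(\C)$,
\begin{align*}
\Tr(W^*T_{1/2}(Z))&=\sum_\sigma(\Tr\otimes\tau)\big((W^*\Delta^{-1}X_\sigma^*)(Z\Delta'^{-1}X'_\sigma)\big),\\
\Tr(W^*T_{-1/2}(Z))&=\sum_\sigma(\Tr\otimes\tau)\big((X'_\sigma\Delta'^{-1}W^*)(X_\sigma^*\Delta^{-1}Z)\big).
\end{align*}
In each line, the squared $L^2$-norms of the first factors sum to $\|W\|^2$, and those of the second factors sum to $\|Z\|^2$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{proposition}\label{Twist}
For any two networks of size $k$, with outputs $u$ and $u'$, and any $t\in\mathbb R$,
\[
|\tau(u_t^*u'_t)-\tau(u^*u')|\leq2|t|.
\]
\end{proposition}

\begin{proof}
We use primes for the data of the second network. By \eqref{GramV}, Lemma \ref{Strip} applies to the single matrices $V^\circ$ and $V'^\circ$, with $\Delta=D$ and $\Delta'=D'$. Call the resulting contractions $S_z$.

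Next, split $\left(\begin{smallmatrix}U_{00}&U_{01}\\U_{10}&U_{11}^\circ\end{smallmatrix}\right)$ into four matrices by keeping one block at a time. By \eqref{GramU} and the unitarity of $U$, these satisfy the hypothesis of Lemma \ref{Strip} with $\Delta=\diag(1,D)$. Do the same for $U'$, and take $z=0$. The resulting contraction preserves block diagonal matrices. It restricts to a contraction
\[
\mathcal T=\begin{pmatrix}\mathcal T_{00}&\mathcal T_{01}\\\mathcal T_{10}&\mathcal T_{11}\end{pmatrix}\quad\text{on}\quad\Mat_k(\C)\oplus\Mat_{n,n'}(\C).
\]
Explicitly, $\mathcal T_{ij}(Z)=E(B_{ji}^*ZB'_{ji})$, where
\begin{gather*}
B_{00}=U_{00},\qquad B_{01}=U_{01}D^{-1/2},\\
B_{10}=D^{-1/2}U_{10},\qquad B_{11}=D^{-1/2}U_{11}^\circ D^{-1/2}.
\end{gather*}

Put $C_t=D^{-\frac12+it}V^\circ D^{-\frac12-it}$, so that $E(C_t^*ZC'_t)=S_{-it}(Z)$. By \eqref{Series},
\[
u_t=B_{00}+\sum_{m\geq0}B_{01}C_t(B_{11}C_t)^mB_{10}.
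\]
Computing inner products one letter at a time, from the left, gives
\begin{equation}\label{Transfer}
E(u_t^*u'_t)=\mathcal T_{00}(1)+\sum_{m\geq0}\mathcal T_{01}S_{-it}(\mathcal T_{11}S_{-it})^m\mathcal T_{10}(1).
\end{equation}
This series converges absolutely, by orthogonality and Cauchy--Schwarz.

For $0<r<1$ and $|\re z|\leq\frac12$, let
\[
F_r(z)=\mathcal T_{00}+r\mathcal T_{01}S_z(1-r\mathcal T_{11}S_z)^{-1}\mathcal T_{10}.
\]
This is a contraction on $\Mat_k(\C)$. To see this, take $Z\in\Mat_k(\C)$ and put $W=(1-r\mathcal T_{11}S_z)^{-1}\mathcal T_{10}Z$. Then $\mathcal T(Z,rS_zW)=(F_r(z)Z,W)$, so
\[
\|F_r(z)Z\|^2+\|W\|^2\leq\|Z\|^2+\|W\|^2.
\]
Consequently $f_r(z)=k^{-1}\Tr(F_r(z)1)$ is analytic and bounded by $1$ on the strip. Cauchy's estimate gives $|f_r'|\leq2$ on the imaginary axis, so $|f_r(-it)-f_r(0)|\leq2|t|$. Let $r\to1$ and use \eqref{Transfer}.
\end{proof}

It remains to show that twisting is far from trivial, however small $t$ is. Fix Haar unitaries $v_1\in M_1$ and $v_2\in M_2$, and let $\Gamma\cong\mathbb F_2$ be the group they generate.

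\begin{lemma}\label{Examples}
Let $t>0$.
\begin{enumerate}[(i)]
\item Each $g\in\Gamma$ is the output of a network of size $1$ for which $g_t=g$.
\item There is a network of size $1$ whose output $u$ lies in $\Gamma''$ and satisfies $\re\tau(u_tu^*)\leq1/8$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). Write $g=x_0y_1x_1\cdots y_nx_n$. Here the $y_j$ are nontrivial powers of $v_2$, and the $x_j$ are powers of $v_1$, nontrivial for $0<j<n$. Take $J=0$ and $V=\diag(y_1,\dots,y_n)$. Index the rows and columns of $U$ by $0,\dots,n$. Put $x_j$ in position $(j,j+1)$ for $j<n$, put $x_n$ in position $(n,0)$, and put zeros elsewhere. The output is $g$ by \eqref{Series}, and twisting has no effect because $D=1$.

(ii). For $l\geq2$, consider the columns $a=l^{-1/2}(v_1^j)_{j=1}^l$ and $b=l^{-1/2}(v_2^j)_{j=1}^l$. They satisfy $a^*a=b^*b=1$, $E(a)=E(b)=0$ and $E(aa^*)=E(bb^*)=l^{-1}1_l$. Hence
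\[
U=\begin{pmatrix}0&0&a^*\\1&0&0\\0&a&aa^*-1\end{pmatrix},\quad
V=\begin{pmatrix}0&b^*\\b&1-bb^*\end{pmatrix},\quad
J=\begin{pmatrix}0&0\\0&(1-l^{-1})1_l\end{pmatrix}
\]
is a network of size $1$, with $n=1+l$. Here $D=\diag(1,s1_l)$, where $s^2=(2l-1)/l^2$. The output $u$ lies in $\Gamma''$ by \eqref{Series}.

The term $m=0$ in the series for $u_t$ is $s^{it}s^{-1}a^*b$, and $\|a^*b\|_2^2=1/l$. By orthogonality,
\[
2-2\re\tau(u_tu^*)=\|u_t-u\|_2^2\geq\frac{|s^{it}-1|^2}{s^2l}\geq\frac{|s^{it}-1|^2}2.
\]
As $l\to\infty$, $t\log s$ tends to $-\infty$ with increments tending to zero. So $l$ can be chosen with $s^{it}$ as near $-1$ as we wish, which proves (ii).
\end{proof}

\begin{theorem}\label{Main}
Let $M_1$ and $M_2$ be diffuse tracial von Neumann algebras, and let $N$ be $M_1*M_2$ or $(M_1*M_2)\vnotimes R$. For every $\eps>0$ there is an $\eps$-isomorphism $\varphi:(N)_1\to(N)_1$ such that
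\[
\sup_{w\in\U(N)}\|\Theta(w)-\varphi(w)\|_2>\frac14
\]
for every normal completely positive contraction $\Theta:N\to N$. The same inequality holds for every normal $*$-homomorphism of $N$ into a semifinite von Neumann algebra containing $N$ as a corner of trace one. In particular, $N$ is not Ulam stable.
\end{theorem}

\begin{proof}
Fix $0<t<1/72^2$. When $N=M$ we use networks of size $1$. When $N=M\vnotimes R$ we use networks of all sizes $2^m$, regarding $\bigcup_m\Mat_{2^m}(M)$ as a dense subalgebra of $N$. Tensoring a network with an identity matrix commutes with twisting and does not change its output in $N$. So any two networks may be assumed to have the same size.

Let $\mathcal Z\subseteq(N)_1\times(N)_1$ consist of the pairs
\[
\big(\tfrac12(u+u'),\ \tfrac12(u_t+u'_t)\big)
\]
arising from two such networks. Both coordinate projections of $\mathcal Z$ are $\|\cdot\|_2$-dense in $(N)_1$, by Lemma \ref{Dense} and because twisting is a bijection on networks. Proposition \ref{Twist} gives
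\begin{equation}\label{Relation}
|\tau(y^*y')-\tau(x^*x')|\leq2t,\qquad (x,y),(x',y')\in\mathcal Z.
\end{equation}

Set $\varphi(1)=1$, noting that $(1,1)\in\mathcal Z$. For any other $x\in(N)_1$, choose $(x',y')\in\mathcal Z$ with $\|x-x'\|_2\leq t$, and set $\varphi(x)=y'$. Then $\varphi$ changes inner products by at most $4t$. If also $(x,y)\in\mathcal Z$, then \eqref{Relation} gives $\|y-y'\|_2^2\leq t^2+8t$. Thus
\begin{equation}\label{Select}
\|\varphi(x)-y\|_2\leq3\sqrt t,\qquad(x,y)\in\mathcal Z,
\end{equation}
and the range of $\varphi$ is $4\sqrt t$-dense.

We may assume that $\eps<1$. For small $t$, Lemma \ref{Isometry} shows that $\varphi$ is an $\eps$-isomorphism to $N$ or to $N^\op$. By \eqref{Select} and Lemma \ref{Examples}(i), $\varphi$ moves each element of $\Gamma$ by at most $3\sqrt t$. Hence
\[
\|\varphi(v_1v_2)-\varphi(v_2)\varphi(v_1)\|_2\geq\sqrt2-9\sqrt t>1,
\]
which excludes the second alternative.

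Suppose that a normal completely positive contraction $\Theta$ is within $1/4$ of $\varphi$ on $\U(N)$, and put $c=\frac14+3\sqrt t$. Take an $N$-bimodule with a vector $\xi$ such that $\langle x\xi y,\xi\rangle=\tau(\Theta(x)y)$. Then $\|\xi\|\leq1$, and $\re\langle g\xi g^*,\xi\rangle\geq1-c$ for $g\in\Gamma$.

Let $\zeta$ be the projection of $\xi$ onto the $\Gamma$-central vectors. It lies in the closed convex hull of the vectors $g\xi g^*$, so $\|\zeta\|^2=\langle\zeta,\xi\rangle\geq1-c$ and $\|\xi-\zeta\|^2\leq c$. By normality, $\zeta$ is central for $\Gamma''$. For the unitary $u$ of Lemma \ref{Examples}(ii), it follows that
\[
\re\tau(\Theta(u)u^*)=\re\langle u\xi u^*,\xi\rangle\geq\|\zeta\|^2-\|\xi-\zeta\|^2\geq1-2c.
\]
But $\|\Theta(u)-u_t\|_2\leq c$ by \eqref{Select}. So $\re\tau(u_tu^*)\geq1-3c>1/8$, a contradiction.

For a homomorphism $\theta$ into $\N$, where $N=e\N e$, apply this to $\Theta=e\theta(\cdot)e$.
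\end{proof}

Combining Theorems \ref{Linear} and \ref{Main} shows that these approximate automorphisms cannot even be approximated by linear maps.

\begin{corollary}
Let $N$ be as in Theorem \ref{Main}. There are a universal constant $c>0$ and $\frac1n$-isomorphisms $\varphi_n:(N)_1\to(N)_1$, each at uniform $\|\cdot\|_2$-distance more than $c$ from every linear map $N\to L^2(N)$. For every free ultrafilter $\omega$ on $\mathbb N$, the formula $(x_n)\mapsto(\varphi_n(x_n))$ determines an automorphism of $N^\omega$ which is not induced by any sequence of automorphisms of $N$.
\end{corollary}

\begin{proof}
With $C$ and $\delta_0$ as in Theorem \ref{Linear}, choose $c\leq\delta_0$ such that $C\sqrt c\leq1/4$. Take $\varphi_n$ from Theorem \ref{Main} with $\eps=\min(c,1/n)$. A linear map within $c$ of $\varphi_n$ would give a homomorphism within $1/4$, which is impossible.

The formula defines an automorphism of $N^\omega$ because the errors tend to zero. Given automorphisms $\alpha_n$ of $N$, choose contractions $x_n$ with $\|\alpha_n(x_n)-\varphi_n(x_n)\|_2>c$. The two automorphisms of $N^\omega$ differ at $(x_n)$.
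\end{proof}

\section{Open questions}\label{S4}

The following questions are not settled by the arguments above.

\begin{enumerate}
\item If there is an $\eps$-isomorphism between two II$_1$ factors, and $\eps$ is small enough, must they be stably isomorphic? Theorem \ref{Linear} gives this when the map is near a linear one. Theorem \ref{Main} shows that in general no isomorphism can be found near the given map, but it does not produce two different factors.
\item Is $R$ the only Ulam stable II$_1$ factor with separable predual? Our construction needs a free product decomposition, and says nothing about factors with property (T).
\item Does Theorem \ref{Main} extend to amalgamated free products such as $L^\infty(X)\rtimes\mathbb F_2$?
\end{enumerate}

\end{document}
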